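\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amssymb,slashed}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cT@}{}
\newcommand{\co}{\overline{T^*}M}
\newcommand{\D}{\slashed{D}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jxi}{\langle\xi\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tind}{t-ind}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
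\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The Atiyah--Singer theorem for systems of real principal type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{index theory, microlocal analysis, radial estimates, Dirac operators}

\begin{abstract}
We determine when a pseudodifferential system of real principal type on a closed manifold is Fredholm on a Sobolev space of variable order, and we compute its index. If non-closed bicharacteristics are dense, the Fredholm property is equivalent to hyperbolicity of the transport of polarizations together with monotonicity of the order. The index is the topological index of an elliptic symbol built from the principal symbol and the stable and unstable polarizations. Sufficiency and the index formula also hold in the scattering calculus. As an application, we obtain the index of Dirac operators with a Higgs field on non-trapping scattering spaces of any signature, including perturbations of Minkowski space.
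\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction and main results}
Many non-elliptic operators become Fredholm on Sobolev spaces whose order varies in phase space. This principle was developed by Vasy \cite{V13,V18} from the radial estimates of Melrose \cite{Me94}, and in hyperbolic dynamics by Faure--Sj\"ostrand \cite{FS} and Dyatlov--Zworski \cite{DZ}. It underlies the construction of Feynman propagators \cite{GHV} and of Lorentzian spectral zeta functions \cite{DW}. Dang, Vasy and Wrochna \cite{DVW} used it to extract local invariants from the Dirac operator on perturbations of Minkowski space; see \cite{SK} for other signatures.

In Riemannian geometry, the global counterpart of such local results is the Atiyah--Singer theorem \cite{AS}. The elliptic theory is also complete in a second sense: ellipticity is necessary for the Fredholm property. To our knowledge, neither statement has had a general analogue for the non-elliptic problems above. Their Fredholm property is obtained from sufficient conditions on the dynamics, and their index is computed case by case. In this paper we prove both statements for systems of real principal type.

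Let $X$ be a closed manifold and let $P\in\Psi^1(X;E,E')$ be a classical operator with principal symbol $p$. Other orders reduce to this one by composing on the left with an invertible elliptic operator. Let $\Sigma\subset S^*X$ be the set where $p$ is not invertible. Following Dencker \cite{De}, we say that $P$ is \emph{of real principal type} if there are a symbol $\tilde p$ of order $0$ and a real scalar symbol $f$ of order $1$ such that
\[
\tilde p\,p=f\cdot\mathrm{Id},\qquad \text{and near $\Sigma$ the function $|\xi|^{-1}f$ is a defining function of $\Sigma$}.
\]
Radial points and trapping are allowed. Examples include wave and Dirac operators in every indefinite signature, and nowhere vanishing vector fields acting on bundles.

The bundle of polarizations $N=\ker p\to\Sigma$ carries Dencker's connection $\cD$ along the Hamilton field $H_f$. This connection involves the subprincipal part of $P$. For real $s\in C^\infty(S^*X)$, consider the operator
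\[
P_s:\{u\in H^s: Pu\in H^s\}\longrightarrow H^s
\]
given by $P$, and the linear flow on $N$ defined by $\cD w=s\,(H_f\log|\xi|)\,w$. We call $s$ \emph{admissible} if:
\begin{enumerate}
\item[(A1)] this flow is hyperbolic, with stable bundle $N_+$ and unstable bundle $N_-$;
\item[(A2)] $H_fs\le0$ wherever $N_+\ne0$, and $H_fs\geq0$ wherever $N_-\neq0$.
\end{enumerate}
We write $\tind$ for the topological index of Atiyah and Singer.

\begin{theorem}[cf.~Theorems \ref{thm:index} and \ref{thm:nec}]\label{thm1}
Let $P$ be of real principal type on a closed manifold, and let $s\in C^\infty(S^*X)$ be real.
\begin{enumerate}
\item If $s$ is admissible, then $P_s$ is Fredholm and
\begin{equation}\label{eq:main}
\ind P_s=\tind\big[\,|\xi|^{-1}p-i\,\tilde p^{\,*}J\,\big].
\end{equation}
Here $J$ is any Hermitian endomorphism of $E$ over $S^*X$ that is positive definite on $N_+$ and negative definite on $N_-$. The symbol in brackets is elliptic.
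\item Suppose that the non-closed bicharacteristics in $T^*X\setminus0$ are dense in the characteristic set. If $P_s$ is Fredholm, then $s$ is admissible.
\end{enumerate}
\end{theorem}

Under the assumption in (2), formula \eqref{eq:main} therefore gives the index of \emph{every} Fredholm realization $P_s$. Moreover, the monotonicity and threshold conditions imposed in propagation and radial estimates turn out to be necessary. Some assumption on closed bicharacteristics is needed: $\frac1i\partial_{x_1}+\frac12$ is invertible on $L^2((\R/2\pi\mathbb Z)^2)$, although its transport is unitary.

In contrast with the elliptic case, the index can depend on $s$ and on the lower order terms of $P$. This dependence is expressed by the integral of $\ch(N_-)\Td(TX\otimes\C)$ over $\Sigma$, see Remark \ref{rem:jump}.

Our second result covers the non-compact setting of \cite{DVW}. We call $P$ \emph{non-trapping} if $\jx\jxi$ is unbounded along every bicharacteristic (Definition \ref{def:nt}). This condition involves only the principal symbol, and it includes the usual dynamics with sources and sinks.

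\begin{theorem}[cf.~Theorem \ref{thm:index} and Proposition \ref{prop:nt}]\label{thm2}
Part {\rm(1)} of Theorem \ref{thm1} holds in the scattering calculus on any compact manifold with boundary, with variable orders of regularity and decay. If $P$ is non-trapping, then for arbitrary lower order terms there are admissible orders with $N_-=0$. For all such orders the index is
\[
\tind\big[\,\jx^{-1}\jxi^{-1}p-i\,\tilde p^{\,*}\,\big].
\]
\end{theorem}

The sign of $f$ can be chosen independently on each component of $\Sigma$. Theorem \ref{thm2} thus assigns an index to each of the choices of direction of propagation that label the distinguished parametrices of Duistermaat--H\"ormander \cite{DH}.

For a Dirac operator, the elliptic symbol in Theorem \ref{thm2} is a constant multiple of the \emph{Riemannian} Dirac symbol. This gives the following result.

\begin{theorem}[cf.~Theorem \ref{thm:dirac}]\label{thm3}
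Let $(M,g)$ be an even-dimensional spin scattering space of arbitrary signature. Let $\Phi:W_L\to W_R$ be a map of Hermitian bundles such that $\Phi/m$ is unitary over $\partial M$ for some $m>0$. If the chiral Dirac operator $\D_\Phi$ with Higgs field $\Phi$ is non-trapping, then its Feynman realization is Fredholm, and
\[
\ind\D_\Phi=\int_M\widehat A(M)\,\ch(W_L,W_R,\Phi).
\]
The non-trapping condition holds on all small perturbations of Minkowski space.
\end{theorem}

\subsection{Idea of proofs, remarks}
The index formula comes from a positive commutator argument in which the multiplier is chosen to be \emph{elliptic}. Hyperbolicity provides a quadratic Lyapunov function $J$ on $N$. We then find an elliptic operator $B$, with principal symbol $J\tilde p-i|\xi|^{-1}p^*$, such that $BP$ is strictly dissipative on $H^s$ up to a compact operator. Hence $BP$ has index zero, and $\ind P_s=-\ind B$. Multipliers that produce positivity go back to Friedrichs \cite{Fr}, and the Lyapunov functions to Lewowicz \cite{Le}.

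For the converse, we test the Fredholm estimates for $P$ and $P^*$ on Gaussian beams of frequency $\hbar^{-1}$. The difficulty is that the weight $|\xi|^s$ adds a term of size $\log(1/\hbar)$ to the transport equation, so that there is no limiting equation. We show instead that the transport over a long fixed time has no singular value near $1$, uniformly in $\hbar$. Counting the singular values below $1$ then forces a single direction of propagation on each component of $\Sigma$ on which $H_fs$ does not vanish identically.

The relation between invertibility and hyperbolicity has a long history in dynamics \cite{Mat,SS,Man,AL,CL}, and a density assumption on non-periodic orbits already appears in Mather's work. Koch--Tataru \cite{KT} related the spectrum of hyperbolic semigroups to transport along rays. Index formulas that depend on lower order terms are known for hypoelliptic operators \cite{BvE}.

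Lorentzian index theory for Dirac operators was initiated by B\"ar--Strohmaier \cite{BS19,BS20}, for compact Cauchy surfaces. It was extended to infinite times by Shen--Wrochna \cite{SW} and to growing potentials by Braverman \cite{Br}. Earlier, Matsui \cite{Mts} and Bunke--Hirschmann \cite{BH} computed the index of Dirac scattering operators. The closest precedent for Theorem \ref{thm3} is the work of Amar \cite{Am}. It treats Feynman problems on asymptotically static spacetimes with compact Cauchy surface by a continuous Wick rotation, a technique used in \cite{GHV} to prove invertibility. These works rely on a time function and use different function spaces, and we do not claim them as special cases. Our argument uses neither a time function nor a Clifford structure.

We prove the converse only on closed manifolds. Massless operators on asymptotically flat spaces are not of real principal type in the scattering sense, and are not treated here.

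\subsection{Plan of the paper}
In \S\ref{s:rpt} we introduce the transport of polarizations and the elliptic symbol. The index formula is proved in \S\ref{s:index}, and the necessity of admissibility in \S\ref{s:nec}. Dirac operators are the subject of \S\ref{s:dirac}.

\section{Systems of real principal type}\label{s:rpt}

\subsection{Notation}
Let $M$ be a compact $n$-dimensional manifold with possibly empty boundary, and let $X$ be its interior. We use the scattering calculus \cite{Me94,V18}; a summary can be found in \cite[\S2]{DVW}.

Let $\co$ be the fiberwise compactified scattering cotangent bundle. Its boundary $\bS$ is the union of fiber infinity and base infinity, which meet at the corner. Let $\jxi^{-1}\le1$ and $\jx^{-1}\le1$ be defining functions of these two faces, and set
\[
h=\jx^{-1}\jxi^{-1}.
\]
If $\partial M=\emptyset$, we take $\jx=1$ and $\jxi=|\xi|$ for large $\xi$, and then $\bS=S^*X$.

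We abbreviate $S^m=S^{m,m}$ and $\Psi^m=\Psi^{m,m}_{\rm sc}$, and put $\Psi^{m+}=\bigcap_{\eta>0}\Psi^{m+\eta}$. The norm of $H^{m,m}_{\rm sc}$ is $\|\cdot\|_m$, and $H^\infty$ is the intersection of these spaces. Operators of negative order are compact on $L^2$. A symbol of order $m$ is \emph{classical} if it is $h^{-m}$ times a smooth section over $\co$.

If $f$ is real and classical of order $1$, then $H_f$ extends to a smooth vector field on $\co$ tangent to both faces. We denote its flow by $\phi_t$. The functions $H_f\log\jxi$ and $H_f\log\jx$ are smooth on $\co$.

All bundles are Hermitian and carry Hermitian connections. The quantization $\Op$ is defined using parallel transport, and $H_f$ acts on sections by covariant differentiation. We put $\Re A=\frac12(A+A^*)$ and $\Im A=\frac1{2i}(A-A^*)$. The following facts are standard \cite{Ho,V18}.

\begin{enumerate}
\item[(C1)] Let $F=\Re\Op(f)$, acting on any of the bundles. If $A\in\Psi^m$ has principal symbol $a$, then $i[F,A]\in\Psi^m$ has principal symbol $H_fa$.
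\item[(C2)] If $q\in S^m$ is Hermitian and $q\geq0$ for small $h$, then $\Re\langle\Op(q)v,v\rangle\geq-C\|v\|^2_{(m-1)/2}$.
\item[(C3)] For real $s,\ell\in C^\infty(\co)$, let $G=s\log\jxi+\ell\log\jx$. There is an invertible operator $\Lambda$ with principal symbol $e^G$, and $H^{s,\ell}=\Lambda^{-1}L^2$ has dual $H^{-s,-\ell}$. Write $A_G=\Lambda A\Lambda^{-1}$. Then
\[
A_G-A\in\Psi^{m-1+}\ \text{ for }A\in\Psi^m,\qquad F_G-F-i\Op(H_fG)\in\Psi^{-1+}.
\]
\end{enumerate}
We also use the elliptic index theorem; see \cite{AS} for $\partial M=\emptyset$, and \cite{Me95} and \cite[\S2]{Ko} in general.
\begin{enumerate}
\item[(C4)] If $B\in\Psi^0$ is classical and its principal symbol $b$ is invertible on $\bS$, then $b$ defines a class $[b]\in K_c(T^*X)$. The operator $B$ is Fredholm on $L^2$, and $\ind B=\tind[b]$.
\end{enumerate}

\subsection{Transport of polarizations}
Let $P\in\Psi^1(M;E,E')$ be classical with principal symbol $p$, where $E$ and $E'$ have equal rank. Put $p_0=hp$, and let $\Sigma\subset\bS$ be the set where $p_0$ is not invertible.

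\begin{definition}\label{def:rpt}
The operator $P$ is \emph{of real principal type} if there are classical symbols $\tilde p$ of order $0$ and $f$ of order $1$, with $f$ real and scalar, such that $f_0=hf$ has the following properties.
\begin{enumerate}
\item[a)] On $\bS$ we have $\tilde p\,p_0=f_0\,\mathrm{Id}$ and $p_0\,\tilde p=f_0\,\mathrm{Id}$.
\item[b)] In a neighborhood of $\Sigma$ in $\bS$, the zero set of $f_0$ is $\Sigma$. The restrictions of $f_0$ to the two faces and to the corner have non-zero differential along $\Sigma$.
\end{enumerate}
\end{definition}

It is enough to have $\tilde p$ and $f$ near $\Sigma$, since both can be multiplied by a cutoff. There the second identity in a) follows from the first by continuity. By a partition of unity, $\tilde p$ and $f$ may even be given only locally, provided the resulting coorientations of $\Sigma$ agree. Since $H_ff=0$, the set $\Sigma$ is invariant under $\phi_t$.

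Let $\tilde P=\Op(\tilde p)$. There are classical $R,R'\in\Psi^0$, with principal symbols $r,r'$, such that
\begin{equation}\label{eq:PP}
\tilde PP=F+R,\qquad P\tilde P=F+R'.
\end{equation}
We define connections along $H_f$, on $E$ and $E'$ respectively, by
\[
\cD=H_f+ir,\qquad\cD'=H_f+ir'.
\]
On $\ker p_0$, the first is Dencker's connection \cite{De}, up to a scalar phase.

\begin{lemma}\label{lem:transport}
Over $\Sigma$ the following statements hold.
\begin{enumerate}
\item $\ran\tilde p=\ker p_0$ and $\ker\tilde p=\ran p_0$, and $N:=\ker p_0$ is a vector bundle.
\item Parallel transport for $\cD$ preserves $N$, and $\cD\tilde p=\tilde p\,\cD'$.
\item The operator $P^*$ is of real principal type, with data $\tilde p^{\,*}$ and $f$. Its parallel transport on $\ker p_0^*$ is dual to that of $P$ on $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $f_0=0$ on $\Sigma$, we have $\ran\tilde p\subset\ker p_0$ and $\ran p_0\subset\ker\tilde p$. Let $V$ be tangent to a face with $Vf_0=1$, and let $p_0v=0$. Differentiating $\tilde pp_0=f_0$ gives $\tilde p\,(Vp_0)v=v$. Hence $\ran\tilde p=\ker p_0$, and the ranks of $p_0$ and $\tilde p$ add up to the rank of $E$. This gives the second equality. Both ranks are lower semicontinuous, so they are locally constant.

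(2) By \eqref{eq:PP}, $P(F+R)=(F+R')P$. Using (C1) we get $H_fp=ipr-ir'p$ to leading order, that is,
\[
\cD'(p_0w)=p_0\cD w+(H_f\log h)\,p_0w.
\]
If $\cD w=0$, then $p_0w$ solves a homogeneous linear equation, so it vanishes along the whole orbit if it vanishes at one point. In the same way, $(F+R)\tilde P=\tilde P(F+R')$ gives $\cD\tilde p=\tilde p\,\cD'$.

(3) We have $\tilde P^*P^*=F+R'^*$, and $H_f+ir'^*$ is the connection dual to $\cD'$. The bundle $\ker p_0^*$ is the annihilator of $\ker\tilde p$. Finally, $\tilde p:E'/\ker\tilde p\to N$ is an isomorphism that intertwines $\cD'$ and $\cD$.
\end{proof}

Given orders $s,\ell$, we write $H_fG=\beta+\mu$, where
\begin{equation}\label{eq:beta}
\beta=s\,H_f\log\jxi+\ell\,H_f\log\jx,\qquad\mu=(H_fs)\log\jxi+(H_f\ell)\log\jx.
\end{equation}
The function $\beta$ is smooth on $\co$, whereas $\mu$ can be unbounded. The equation $\cD w=\beta w$ defines a smooth linear flow $\cT_t$ on $E\to\co$. It covers $\phi_t$ and preserves $N$.

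\begin{definition}\label{def:adm}
The orders $s,\ell$ are \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $\cT_t$ is hyperbolic on $N$. That is, there is a continuous invariant splitting $N=N_+\oplus N_-$ such that $|\cT_{\pm t}w|\le Ce^{-ct}|w|$ for $w\in N_\pm$ and $t\geq0$, with $c>0$.
\item[(A2)] $\pm H_fs\le0$ and $\pm H_f\ell\le0$ at every point of $\Sigma$ where $N_\pm\ne0$.
\end{enumerate}
We denote by $P_{s,\ell}$ the operator $P:\{u\in H^{s,\ell}:Pu\in H^{s,\ell}\}\to H^{s,\ell}$. If $\partial M=\emptyset$, the order $\ell$ is omitted.
\end{definition}

\subsection{Hyperbolic linear flows}
The next lemma is classical \cite{SS,Man}. We include the short proof.

\begin{lemma}\label{lem:hyp}
Let $\cT_t$ be a continuous linear flow on a Hermitian bundle $N$ over a compact metric space. Suppose that it has no non-zero bounded orbit.
\begin{enumerate}
\item There is $T>0$ such that $\max(|\cT_Tw|,|\cT_{-T}w|)\geq2|w|$ for all $w\in N$.
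\item If the dual flow has no non-zero bounded orbit either, then $\cT_t$ is hyperbolic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise there are unit vectors $w_j$ with $|\cT_{\pm j}w_j|<2$. Let $m_j$ be the maximum of $|\cT_tw_j|$ over $|t|\le j$, attained at $t_j$. If $m_j$ is bounded along a subsequence, a limit point of $w_j$ has a bounded orbit. If $m_j\to\infty$, then $j-|t_j|\to\infty$, and a limit point of $\cT_{t_j}w_j/m_j$ has a bounded orbit.

(2) For $w\neq0$ put $x_k=|\cT_{kT}w|$. By (1), the inequality $x_k\geq x_{k-1}$ implies $x_{k+1}\geq2x_k$. An orbit that is bounded for $t\geq0$ therefore has $x_k$ strictly decreasing, and then (1) gives $x_k\le x_{k-1}/2$. So the set $N_+$ of such vectors, together with the zero section, is closed and uniformly contracted. The same holds in negative time for a set $N_-$, and $N_+\cap N_-=0$.

Let $V$ be a complement of $N_+$ in one fiber. By compactness of its unit sphere, there is $k_0$ such that $x_{k+1}\geq2x_k$ for all $k\geq k_0$ and all $w\in V$. Hence the limit points of unit vectors in $\cT_{kT}V$, as $k\to\infty$, lie in $N_-$. It follows that the angle between $\cT_{kT}V$ and $N_+$ stays bounded below. A covector annihilating $N_+$ thus has a dual orbit that is bounded for $t\geq0$.

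Arguing similarly in negative time, we see that a covector annihilating $N_++N_-$ has a bounded orbit, and so vanishes. Thus $N=N_+\oplus N_-$. The splitting is continuous because both summands are closed.
\end{proof}

\subsection{The elliptic symbol}
For a smooth Hermitian endomorphism $J$ of $E\to\co$, we set
\[
p_J=p_0-i\,\tilde p^{\,*}J.
\]

\begin{lemma}\label{lem:ell}
If the form $\langle J\cdot,\cdot\rangle$ is non-degenerate on $N$, then $p_J$ is invertible on $\bS$. Given a splitting $N=N_+\oplus N_-$, the class $[p_J]$ is the same for all $J$ such that $\pm J>0$ on $N_\pm$.
\end{lemma}

\begin{proof}
On $\bS$ we have $p_J^*p_0=p_0^*p_0+if_0J$. Suppose $p_Jv=0$ with $v\ne0$. The real part of $\langle p_0v,p_Jv\rangle=0$ gives $p_0v=0$. So we are at a point of $\Sigma$, with $v\in N$ and $\tilde p^{\,*}Jv=0$. Then $Jv$ is orthogonal to $\ran\tilde p=N$, contradicting non-degeneracy. For the second claim, the $J$ in question are non-degenerate on $N$ and form a convex set.
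\end{proof}

\section{The index formula}\label{s:index}

\subsection{Elliptic multipliers}
For $J$ as above, put
\[
\dot J=H_fJ+2\Im(Jr)+2\beta J.
\]
Then $\frac{d}{dt}\langle J\cT_tw,\cT_tw\rangle=\langle\dot J\cT_tw,\cT_tw\rangle$.

\begin{proposition}\label{prop:mult}
Suppose that, as forms on $N$,
\begin{equation}\label{eq:Lyap}
J\text{ is non-degenerate},\qquad\dot J<0,\qquad(H_fs)J\le0,\qquad(H_f\ell)J\le0.
\end{equation}
Then $P_{s,\ell}$ is Fredholm and $\ind P_{s,\ell}=\tind[p_J]$.
\end{proposition}

\begin{proof}
Conjugating by $\Lambda$, we may consider $P_G$ on $L^2$, with its maximal domain.

\step{1} We show that the Hermitian symbol
\[
q=-\tfrac12\dot J-\mu J+h^{-1/2}p_0^*p_0\in S^{1/2}
\]
is bounded below by a positive constant for small $h$. Away from $\Sigma$ this is clear, because $\mu=O(\log(1/h))$.

Let $z\in T^*X$ be close to $\Sigma$ and let $v\in E_z$. One of the two boundary defining functions is at most $h^{1/2}$ at $z$. By Definition \ref{def:rpt} b), there is therefore $\rho\in\Sigma$ whose distance from $z$ in $\co$ is at most $C(|f_0(z)|+h^{1/2})$. Put
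\[
\epsilon=|p_0(z)v|+h^{1/2}|v|.
\]
Since $\tilde pp_0=f_0+O(h)$, we have $|f_0(z)||v|\le C\epsilon$, and so $\dist(z,\rho)|v|\le C\epsilon$. In a local trivialization this gives $|p_0(\rho)v|\le C\epsilon$. Hence $|v-v_0|\le C\epsilon$ for some $v_0\in N_\rho$.

Replacing $(z,v)$ by $(\rho,v_0)$ changes each of the smooth forms $\dot J$, $(H_fs)J$ and $(H_f\ell)J$ by $O(\epsilon|v|)$. The two logarithms in \eqref{eq:beta} are non-negative and their sum is $\log(1/h)$. So \eqref{eq:Lyap} gives
\[
\langle qv,v\rangle\geq c|v|^2-C\log(1/h)\,\epsilon|v|+h^{-1/2}|p_0v|^2.
\]
For small $h$ the right-hand side is at least $\frac c2|v|^2$.

\step{2} Let $\mathsf J=\Re\Op(J)$ and $A=\Op(h^{1/2})$, and define
\[
B=\mathsf J\tilde P_G-iP_G^*A^*A,\qquad Q=BP_G.
\]
Modulo $\Psi^{-1+}$, the operator $B$ is classical of order $0$ with principal symbol $J\tilde p-ip_0^*=-ip_J^*$. By Lemma \ref{lem:ell} and (C4), it is Fredholm on $L^2$ and
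\begin{equation}\label{eq:indB}
\ind B=-\tind[p_J].
\end{equation}

By \eqref{eq:PP} and (C3), $\tilde P_GP_G=F+R+i\Op(\beta+\mu)$ modulo $\Psi^{-1+}$. Then (C1) shows that $\Im(\mathsf J\tilde P_GP_G)=\Op(\frac12\dot J+\mu J)$ modulo $\Psi^{-1+}$. For $v\in H^\infty$ we obtain
\[
-\Im\langle Qv,v\rangle\geq-\Re\big\langle\Op(\tfrac12\dot J+\mu J)v,v\big\rangle+\|AP_Gv\|^2-C\|v\|^2_{-1/4}.
\]
Next, using $P-P_G\in\Psi^{0+}$, then interpolation and the ellipticity of $A$,
\[
\Re\big\langle\Op(h^{-1/2}p_0^*p_0)v,v\big\rangle\le C\|P_Gv\|_{-3/4}^2+C\|v\|_{-1/4}^2\le\|AP_Gv\|^2+C'\|v\|_{-1/4}^2.
\]
Step 1 and (C2) now give
\begin{equation}\label{eq:diss}
-\Im\langle Qv,v\rangle\geq c\|v\|^2-C\|v\|_{-1/4}^2,\qquad v\in H^\infty.
\end{equation}

\step{3} Let $K\geq0$ be the compact operator with $\langle Kv,v\rangle=C\|v\|_{-1/4}^2$, where $C$ is the constant in \eqref{eq:diss}. Then
\begin{equation}\label{eq:lower}
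\|(Q-iK)v\|\geq c\|v\|,\qquad\|(Q-iK)^*v\|\geq c\|v\|,\qquad v\in H^\infty.
\end{equation}
The space $H^\infty$ is a core for the maximal realizations of $Q$ and $Q^*$ on $L^2$. Indeed, let $\chi\in C_{\rm c}^\infty(\R)$ equal $1$ near $0$. The smoothing operators $\Op(\chi(\tau/h))$ are bounded in $\Psi^0$ and tend strongly to $1$ as $\tau\to0$. They have scalar symbols and $Q\in\Psi^1+\Psi^{0+}$. So their commutators with $Q$ and $Q^*$ are uniformly bounded on $L^2$ and tend strongly to $0$.

Thus \eqref{eq:lower} shows that $Q-iK$ is bijective from its maximal domain to $L^2$. Hence $Q=BP_G$ is Fredholm of index $0$. Since $B$ is elliptic, $Q$ and $P_G$ have the same maximal domain. It follows that $P_G$ is Fredholm with $\ind P_G=-\ind B$, and we conclude by \eqref{eq:indB}.
\end{proof}

\begin{theorem}\label{thm:index}
Let $P\in\Psi^1(M;E,E')$ be of real principal type, and let $s,\ell$ be admissible. Then $P_{s,\ell}$ is Fredholm, and $\ind P_{s,\ell}=\tind[p_J]$ for every $J$ such that $\pm J>0$ on $N_\pm$.
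\end{theorem}

\begin{proof}
By Lemma \ref{lem:ell} it suffices to treat one such $J$. Define it by
\[
\langle Jw,w\rangle=\int_0^T\big(|\cT_{-t}w|^2-|\cT_tw|^2\big)\,dt.
\]
Then $J$ is smooth on $\co$, and
\[
\langle\dot Jw,w\rangle=2|w|^2-|\cT_Tw|^2-|\cT_{-T}w|^2.
\]
For large $T$, condition (A1) implies that $\dot J<0$ on $N$ and $\pm J>0$ on $N_\pm$. At points where $N_+$ and $N_-$ are both non-zero, (A2) gives $H_fs=H_f\ell=0$. At the other points $J$ is definite on $N$, and (A2) gives the last two inequalities in \eqref{eq:Lyap}. So Proposition \ref{prop:mult} applies.
\end{proof}

\begin{remark}\label{rem:jump}
When $\partial M=\emptyset$, the dependence on the splitting can be made explicit. Extend $N$ to a neighborhood of $\Sigma$ as the spectral subspace of $p_0^*p_0$ for the eigenvalues near $0$. On $N\oplus N^\perp$ we then have
\[
p_0=f_0\alpha\oplus p',\qquad\tilde p=\alpha^{-1}\oplus f_0p'^{-1},
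\]
with $\alpha$ and $p'$ isomorphisms onto their ranges. After a homotopy, $N_\pm$ are smooth and orthogonal for the metric $\alpha^*\alpha$. Let $\pi_\pm$ be the corresponding projections and let $\chi\geq0$ be a cutoff near $\Sigma$.

For $J=\chi\,\alpha^*\alpha(\pi_+-\pi_-)\oplus0$ we get $p_J=\alpha\big(f_0-i\chi(\pi_+-\pi_-)\big)\oplus p'$. This differs from the symbol for $N_-=0$ by the factor $(f_0+i\chi)/(f_0-i\chi)$ on $N_-$, which winds once across $\Sigma$. The cohomological form of (C4) therefore yields
\[
\ind P_s=\tind[p_0-i\tilde p^{\,*}]\pm\int_\Sigma\ch(N_-)\,\Td(TX\otimes\C).
\]
Here $\Sigma$ is cooriented by $df_0$, and the sign depends only on $n$ and on orientation conventions.
\end{remark}

\begin{remark}
Every class $[p_J]$ in Lemma \ref{lem:ell} occurs for suitable lower order terms, whatever the dynamics. Replacing $P$ by $P-ik\Op(\tilde p^{\,*}J)$ adds $-2kJ\tilde p\tilde p^{\,*}J$ to $\dot J$, and this form is negative definite on $N$. For large $k$, Proposition \ref{prop:mult} then applies with $s=\ell=0$.
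\end{remark}

\subsection{Non-trapping systems}
Put $\beta_0=H_f\log(1/h)$ and
\[
e_t(\rho)=\exp\int_0^t\beta_0(\phi_\tau\rho)\,d\tau.
\]
In the interior of $\co$, this is the factor by which $\jx\jxi$ changes along the flow.

\begin{definition}\label{def:nt}
The operator $P$ is \emph{non-trapping} if $\sup_{t\in\R}e_t(\rho)=\infty$ for every $\rho\in\Sigma$.
\end{definition}

This does not depend on the sign chosen for $f$ on each component of $\Sigma$. Escape functions like the one below are familiar from \cite{FS,CdV}.

\begin{proposition}\label{prop:nt}
The operator $P$ is non-trapping if and only if there is a real $\omega\in C^\infty(\co)$ with
\begin{equation}\label{eq:escape}
H_f\omega+\beta_0\omega>0\quad\text{on }\Sigma.
\end{equation}
In that case there are admissible orders with $N_-=0$. For all such orders, $\ind P_{s,\ell}=\tind[p_0-i\tilde p^{\,*}]$.
\end{proposition}

\begin{proof}
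Suppose $P$ is non-trapping. Apply Lemma \ref{lem:hyp} (1) to the flow $e_t$ on the trivial line bundle over $\Sigma$, and set $\omega=\int_0^T(e_t-e_{-t})\,dt$. Since $(H_f+\beta_0)e_t=\partial_te_t$, we get
\[
(H_f+\beta_0)\omega=e_T+e_{-T}-2>0\quad\text{on }\Sigma.
\]
Conversely, assume \eqref{eq:escape}. Then $a(t)=e_t(\rho)\,\omega(\phi_t\rho)$ satisfies $\dot a\geq ce_t\geq c'|a|$. So $a$ is unbounded, and hence so is $e_t(\rho)$.

Now choose $\delta>0$ such that $H_f\omega\geq c>0$ on $\Sigma\cap\{|\omega|\le\delta\}$. Let $\chi$ be smooth and non-decreasing, with $\chi=\pm1$ on $\pm[\delta,\infty)$. Put $s=\ell=-k\chi(\omega)$ with $k>0$. Then $H_fs\le0$ on $\Sigma$, and $\beta=s\beta_0$.

Each orbit in $\Sigma$ meets $\{|\omega|\le\delta\}$ in at most one interval, of uniformly bounded length. Outside that interval, \eqref{eq:escape} gives
\[
\beta\le-kc'+k\sgn(\omega)\,H_f\log|\omega|,
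\]
and $\log|\omega|$ is bounded. Hence $\int_0^t\beta(\phi_\tau\rho)\,d\tau\le k(C-c't)$ for $t\geq0$, with $C$ and $c'>0$ independent of $k$. Parallel transport for $\cD$ grows at most at a fixed exponential rate. So $\cT_t$ contracts all of $N$ when $k$ is large. The last claim is Theorem \ref{thm:index} with $J=1$.
\end{proof}

\begin{remark}
Suppose that every orbit in $\Sigma$ tends, in each time direction, to one of finitely many compact invariant sets, such as the radial sets of \cite{V13,DVW}. If $\cT_t$ is uniformly contracting over these sets, then (A1) holds with $N_-=0$, by Lemma \ref{lem:hyp}. At radial sets this contraction is the usual threshold condition.
\end{remark}

\begin{example}
Let $L$ be a line bundle over the torus $(\R/2\pi\mathbb Z)^2$, and let $P=\frac1i\nabla_Y$ with $Y=\partial_x+\sin y\,\partial_y$. Then $p=\xi+\eta\sin y$, and $\Sigma$ has two components, on which $\pm\eta>0$. Along the flow, $\dot y=\sin y$ and $\dot\eta=-\eta\cos y$, so $P$ is non-trapping.

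The choice $\tilde p=1$ gives index $0$. If $\tilde p=\sgn\eta$ near $\Sigma$, then $p_0-i\tilde p^{\,*}$ is homotopic to the Cauchy--Riemann symbol $\xi-i\eta$. This realization of the real vector field $Y$ has index $\pm\deg L$, with the sign fixed by the orientation.
\end{example}

\section{Necessity of hyperbolicity}\label{s:nec}

In this section $\partial M=\emptyset$. We take $p$, $\tilde p$, $f$ and $s$ homogeneous for large $\xi$, so that $G=s\log|\xi|$ there. A bicharacteristic is an integral curve of $H_f$ in the cone over $\Sigma$. It is \emph{closed} if it is periodic in $T^*X\setminus0$.

\begin{theorem}\label{thm:nec}
Suppose that the non-closed bicharacteristics are dense in the cone over $\Sigma$. If $P_s$ is Fredholm, then $s$ is admissible.
\end{theorem}

\subsection{Beams}
We identify $S^*X$ with the set of unit covectors. For $\rho\in\Sigma$, let $\gamma(t)\in T^*X\setminus0$ be the bicharacteristic with $\gamma(0)=\rho$, and put $\gamma_\hbar=\hbar^{-1}\gamma$.

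Fix a dilation invariant Riemannian metric on $T^*X\setminus0$. Since $df\neq0$, the field $H_f$ has no zeros on the cone over $\Sigma$. So there are $t_0,c>0$ such that
\begin{equation}\label{eq:short}
\dist(\gamma(t),\gamma(t'))\geq c|t-t'|\quad\text{for }|t-t'|\le t_0.
\end{equation}
For $T\geq t_0$ we put
\[
d_T(\rho)=\min\big\{\dist(\gamma(t),\gamma(t')):\ |t|,|t'|\le T,\ |t-t'|\geq t_0\big\}.
\]
This number is positive if $\gamma$ is not closed.

A \emph{wave packet} at $z=(x_0,\xi_0)$ is an $\hbar$-dependent section which, modulo $O(\hbar^\infty)$ in $C^\infty$, is supported in a chart around $x_0$ and has the form
\[
\hbar^{-n/4}e^{i(x-x_0)\cdot\xi_0/\hbar}\,\varphi_\hbar\big((x-x_0)/\sqrt\hbar\big),
\]
with $\varphi_\hbar$ bounded in the Schwartz space. We use three standard facts \cite{PU,CR}. They hold uniformly for $z,z'$ in compact subsets of $T^*X\setminus0$, for bounded $t$, and for bounded families of operators.
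\begin{enumerate}
\item[(W1)] If $A\in\Psi^m$ and $u$ is a wave packet at $z$, then so is $\hbar^mAu$. If $A$ acts on functions and has symbol $a$, then so is $\hbar^{m-1/2}(A-a(z/\hbar))u$.
\item[(W2)] The inner product of wave packets at $z$ and $z'$ is $O\big((1+\dist(z,z')/\sqrt\hbar)^{-k}\big)$ for every $k$.
\item[(W3)] The group $e^{-itF}$ maps wave packets at $z$ to wave packets at $\exp(tH_f)z$.
\end{enumerate}

Let $u_0$ be the scalar wave packet at $\rho$ with profile $\pi^{-n/4}e^{-|y|^2/2}$, cut off to a chart in which the metric is Euclidean at the base point of $\rho$. Put $u_t=e^{-itF}u_0$.

\begin{lemma}\label{lem:beam}
For every $T\geq t_0$ there are $C_T,\hbar_T>0$ with the following property. Let $\rho\in\Sigma$ and $\hbar\le\min(\hbar_T,d_T(\rho)^4)$. There is a number $c_\hbar\simeq\hbar^{-1/4}$ such that, for every smooth family $A_t\in\Psi^{1/16}(X;\C,E)$ compactly supported in $|t|<T$, the section
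\[
I(A)=c_\hbar\int A_tu_t\,dt
\]
satisfies
\[
\Big|\,\|I(A)\|-\big\|a_t(\gamma_\hbar(t))\big\|_{L^2(dt)}\Big|\le C_T\,\hbar^{1/8}\,|A|.
\]
Here $a_t$ is the symbol of $A_t$, and $|A|$ is a seminorm of the family.
\end{lemma}

\begin{proof}
Let $\kappa(\tau)=\langle u_\tau,u_0\rangle$, so that $\langle u_t,u_{t'}\rangle=\kappa(t-t')$. Since $f(\rho)=0$, the operator $\sqrt\hbar\,F$ acts on the profiles of wave packets at $\rho$ as the quantization of the linear form $df(\rho)$, up to $O(\sqrt\hbar)$. By Duhamel's formula,
\[
\kappa(\sqrt\hbar\,\sigma)\to e^{-\sigma^2|df(\rho)|^2/4}\quad\text{as }\hbar\to0,
\]
locally uniformly in $\sigma$ and uniformly in $\rho$. By \eqref{eq:short}, (W2) and dominated convergence, the real number $\int_{-t_0}^{t_0}\kappa\,d\tau$ is positive and comparable to $\sqrt\hbar$. We define $c_\hbar^{-2}$ to be this number.

Assume $|A|\le1$, and expand
\[
\|I(A)\|^2=c_\hbar^2\iint\langle A_{t'}^*A_tu_t,u_{t'}\rangle\,dt\,dt'.
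\]
Where $|t-t'|\geq t_0$, the centers of the two packets are at least $\hbar^{1/4}$ apart, and the integrand is $O(\hbar^\infty)$ by (W2). Where $|t-t'|\le t_0$, we apply (W1) to $A_{t'}^*A_t\in\Psi^{1/8}$ and use $A_{t'}-A_t=O(|t-t'|)$. Together with (W2), this shows that the integrand equals
\[
|a_t(\gamma_\hbar(t))|^2\,\kappa(t-t')+O\Big(\hbar^{1/2-1/8}\big(1+|t-t'|/\sqrt\hbar\big)^{-2}\Big).
\]
Integration gives $\|I(A)\|^2=\int|a_t(\gamma_\hbar(t))|^2dt+O(\hbar^{3/8})$, which implies the claim.
\end{proof}

\subsection{An estimate along bicharacteristics}
Write $G_\hbar(t)=G(\gamma_\hbar(t))$ and $s(t)=s(\gamma(t))$. Then
\begin{equation}\label{eq:Gdot}
\dot G_\hbar=\dot s\,\log|\gamma_\hbar|+\beta(\gamma).
\end{equation}

\begin{proposition}\label{prop:ode}
Suppose $P_s$ is Fredholm. There are $C_0$ and $k$ such that, for every $T\geq t_0$, there are $C_T,\hbar_T>0$ with the following property. If $\rho\in\Sigma$ and $\hbar\le\min(\hbar_T,d_T(\rho)^4)$, then every $w\in C_{\rm c}^\infty((-T,T);\gamma^*N)$ satisfies
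\begin{equation}\label{eq:ode}
\|w\|_{L^2}\le C_0\big\|(\cD-\dot G_\hbar)w\big\|_{L^2}+C_T\,\hbar^{1/8}\|w\|_{C^k}.
\end{equation}
The same holds on the dual bundle of $N$, with the dual connection and with $-G_\hbar$ in place of $G_\hbar$.
\end{proposition}

It is essential that $C_0$ does not depend on $T$.

\begin{proof}
Since $P_G$ has closed range and finite dimensional kernel on $L^2$,
\begin{equation}\label{eq:fred}
\|v\|\le C\|P_Gv\|+C\|v\|_{-1},\qquad v\in C^\infty(X;E).
\end{equation}
Let $w'$ be the section of $E'$ along $\gamma$ that is orthogonal to $\ker\tilde p=\ran p_0$ and satisfies $\tilde pw'=w$. Decompose
\[
(\cD'-\dot G_\hbar)w'=e+p_0y,\qquad e\perp\ran p_0,\quad y\perp N.
\]
The section $y$ does not depend on $\hbar$. By Lemma \ref{lem:transport}, $\tilde pe=(\cD-\dot G_\hbar)w$. Hence
\[
|e|\le C\,|(\cD-\dot G_\hbar)w|,
\]
where $C$ depends only on $\tilde p$.

For each $t$, extend $w'(t)$ and $y(t)$ to homogeneous symbols $w'_t$ and $y_t$ of order $0$ that take these values at $\gamma(t)$. We do this smoothly in $t$ and linearly in the data, for instance by radial parallel transport in a small ball of $S^*X$ and a cutoff. Set
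\[
v=I(A),\qquad A_t=\tilde P_G\Op(w'_t)+i\Op(hy_t).
\]
The symbol of $A_t$ at $\gamma_\hbar(t)$ is $w(t)$, up to $O(\hbar^{1/2})$ times a $C^k$ norm of $w$.

Since $Fu_t=i\partial_tu_t$, integration by parts gives, for any family $Z_t$,
\[
F\,I(Z)=I\big([F,Z_t]-i\partial_tZ_t\big).
\]
Moreover, $P_G\tilde P_G=F+R'+i\Op(H_fG)$ modulo $\Psi^{-1+}$. Therefore $P_Gv=I(A')$ for a family $A'_t\in\Psi^{0+}$ whose symbol at $\gamma_\hbar(t)$ is
\[
-i(\cD'-\dot G_\hbar)w'+ip_0y=-ie,
\]
up to an error of the same size as before. Finally, (W1) gives $\|v\|_{-1}=O(\hbar^{1/2})\|w\|_{C^k}$. Applying Lemma \ref{lem:beam} to $v$ and to $P_Gv$ in \eqref{eq:fred} proves \eqref{eq:ode}.

The adjoint of $P_s$ is Fredholm and acts as $P^*$ on smooth sections of $H^{-s}$. So the same argument applies to $P^*$ and $-s$. By Lemma \ref{lem:transport} (3), this gives the dual statement.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nec}}
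We call $w$ a \emph{solution} if $\cD w=\dot G_\hbar w$ along $\gamma$. A \emph{dual solution} solves the dual equation. The pairing of a solution with a dual solution is constant in $t$. For a solution $w$ and a cutoff $\chi\in C_{\rm c}^\infty((-T,T))$, \eqref{eq:ode} and \eqref{eq:Gdot} give
\begin{equation}\label{eq:hardy}
\|\chi w\|_{L^2}\le C_0\|\dot\chi w\|_{L^2}+C_{T,\chi}\,\hbar^{1/8}\big(\log\tfrac1\hbar\big)^k\sup_{\operatorname{supp}\chi}|w|.
\end{equation}
The same holds for dual solutions.

\step{1} \emph{The function $s$ is monotone along each bicharacteristic.}
Suppose that $t_-<t_*<t_+$ and $s(t_*)>\max(s(t_-),s(t_+))$. This is an open condition on $\rho$, so we may assume that $\gamma$ is not closed. We may also assume that $t_*$ maximizes $s$ on $[t_-,t_+]$.

Choose $\chi\in C_{\rm c}^\infty((t_-,t_+))$, equal to $1$ near $t_*$, such that $s\le s(t_*)-\delta$ on the support of $\dot\chi$ for some $\delta>0$. Take a solution with $|w(t_*)|=1$. Then $|w(t)|\simeq\hbar^{s(t_*)-s(t)}$ on $[t_-,t_+]$. The left-hand side of \eqref{eq:hardy} is at least $c(\log\frac1\hbar)^{-1/2}$, while the right-hand side is bounded by a positive power of $\hbar$. This is impossible as $\hbar\to0$.

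Dual solutions exclude $s(t_*)<\min(s(t_-),s(t_+))$ in the same way. A continuous function on $\R$ that admits neither kind of triple is monotone.

\step{2} \emph{A gap in the singular values.}
Let $\cT^\hbar(\rho):N_{\gamma(-T)}\to N_{\gamma(T)}$ be the map sending $w(-T)$ to $w(T)$ for solutions $w$. We claim that, for a sufficiently large fixed $T$, there is $\hbar_T>0$ such that $\cT^\hbar(\rho)$ has no singular value in $[\frac14,4]$ whenever $\hbar\le\min(\hbar_T,d_{T+2}(\rho)^4)$.

Suppose that $\sigma\in[\frac14,4]$ is a singular value. Taking singular vectors, we obtain a solution $w$ and a dual solution $w^\dagger$ with pairing $1$ and
\[
|w(-T)|=|w^\dagger(-T)|=1,\qquad|w(T)|=\sigma,\qquad|w^\dagger(T)|=\sigma^{-1}.
\]
We may assume that $\dot s\le0$ on $\gamma$; otherwise we exchange the roles of $w$ and $w^\dagger$. For small $\hbar_T$ we have $\log|\gamma_\hbar|\geq0$ on $[-T-2,T+2]$. So by \eqref{eq:Gdot} there is $C_1$, independent of $T$ and $\hbar$, such that on this interval
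\[
|w(t+\tau)|\le e^{C_1\tau}|w(t)|,\qquad|w^\dagger(t-\tau)|\le e^{C_1\tau}|w^\dagger(t)|,\qquad\tau\geq0.
\]

Apply \eqref{eq:hardy} to $w$, with a cutoff that rises on $[-T,-T+1]$ and falls on $[T,T+1]$. Apply it to $w^\dagger$, with a cutoff that rises on $[-T-1,-T]$ and falls on $[T-1,T]$. In both cases the solution is bounded by $4e^{C_1}$ where the cutoff varies, and by a constant depending on $T$ on its whole support. For small $\hbar_T$ we obtain
\[
2T-2\le\int_{-T+1}^{T-1}|w|\,|w^\dagger|\,dt\le C_2,
\]
with $C_2$ independent of $T$. The claim follows by fixing $T>1+C_2/2$.

\step{3} \emph{After decreasing $\hbar_T$, the map $\cT^\hbar(\rho)$ has no singular value in $(\frac12,2)$, for any $\rho\in\Sigma$ and any $\hbar\le\hbar_T$.}
By density and continuity, we may assume that $d=d_{T+2}(\rho)>0$. By Step 2, it remains to consider $d^4<\hbar\le\hbar_T$.

Two points of $\gamma$, separated by a time $\tau\in[t_0,2T+4]$, are at distance $d$. The flow is Lipschitz, so $\dist(\gamma(t),\gamma(t+\tau))\le C_Td$ for all $|t|\le T$. Cover $[-T,T]$ by at most $2T/t_0+1$ intervals of length $\tau$. Since $s$ is monotone along $\gamma$, we get
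\[
|s(T)-s(-T)|\le C_T\,d.
\]
Now $\cT^\hbar(\rho)$ equals $\cT^{d^4}(\rho)$ times the scalar $(d^4/\hbar)^{s(T)-s(-T)}$. The logarithm of this scalar is at most $4C_T\,d\log(1/d)$ in absolute value, and $d\le\hbar_T^{1/4}$. For small $\hbar_T$ the scalar therefore lies in $[\frac12,2]$. Step 2, applied at $d^4$, proves the assertion.

\step{4} Let $\Sigma_j$ be a connected component of $\Sigma$. By Step 3, the number $\nu$ of singular values of $\cT^\hbar(\rho)$ below $1$ is constant on $\Sigma_j\times(0,\hbar_T]$.

Suppose that $H_fs(\rho)<0$ at some $\rho\in\Sigma_j$. By Step 1, $s(T)<s(-T)$ on that orbit, so $\cT^\hbar(\rho)\to0$ as $\hbar\to0$. Hence $\nu$ is the rank of $N$. Similarly, if $H_fs>0$ somewhere on $\Sigma_j$, then $\nu=0$. The two cases exclude each other.

In the first case, $H_fs\le0$ on $\Sigma_j$ and $\|\cT^\hbar\|\le\frac12$ throughout $\Sigma_j$. Fix $\hbar=\hbar_T$, and let $L$ bound $\log|\gamma_\hbar|$ on $[-T,T]$ for all $\rho$. By \eqref{eq:Gdot}, for $\rho'\in\Sigma_j$,
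\[
\big\|\cT_{2T}|_{N_{\rho'}}\big\|\le\tfrac12\exp\Big(L\big(s(\rho')-s(\phi_{2T}\rho')\big)\Big).
\]
When this is iterated, the exponents telescope, and $\|\cT_{2lT}|_N\|\le2^{-l}e^{2L\sup|s|}$ over $\Sigma_j$ for all $l\geq1$. So (A1) and (A2) hold on $\Sigma_j$ with $N_-=0$. In the second case they hold with $N_+=0$, by reversing time.

It remains to treat the case $H_fs\equiv0$ on $\Sigma_j$, where (A2) is automatic. Here $\dot G_\hbar=\beta$, so the solutions are the orbits of $\cT_t$ and do not depend on $\hbar$. Letting $\hbar\to0$ in \eqref{eq:hardy} gives
\[
\|\chi w\|_{L^2}\le C_0\|\dot\chi w\|_{L^2},\qquad\chi\in C_{\rm c}^\infty(\R),
\]
along non-closed bicharacteristics. By density it holds along all of them. If $w$ is bounded, we replace $\chi(t)$ by $\chi(t/R)$. The right-hand side is then $O(R^{-1/2})$, and letting $R\to\infty$ gives $w=0$. The same holds for dual solutions. Lemma \ref{lem:hyp} now gives (A1). \qed

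\section{Dirac operators}\label{s:dirac}

\subsection{Dirac operators with a Higgs field}
Let $M$ be spin and of even dimension, and let $g$ be a scattering metric of any signature. Choose an orthogonal splitting ${}^{\rm sc}T^*M=T_+\oplus T_-$ with $\pm g^{-1}>0$ on $T_\pm$. Changing the sign on $T_-$ gives a Riemannian scattering metric $\hat g$.

Let $S=S^+\oplus S^-$ be the spinor bundle of $\hat g$, and let $\hat c$ be its Clifford multiplication, normalized so that $\hat c(\xi)$ is Hermitian with square $|\xi|^2_{\hat g}$. The grading is the one for which the Riemannian index density is $\widehat A\,\ch$. Then
\[
c(\xi)=\hat c(\xi_+)-i\,\hat c(\xi_-)
\]
satisfies $c(\xi)^2=g^{-1}(\xi,\xi)$, so it is a Clifford multiplication for $g$. The identity we need is
\begin{equation}\label{eq:wick}
c(\xi)-i\,c(\xi)^*=(1-i)\,\hat c(\xi).
\end{equation}

Let $W=W_L\oplus W_R$ be a Hermitian bundle over $M$ with a connection preserving the summands. The twisted Dirac operator $\D=\sum_jc(e^j)\nabla_{e_j}$ on $S\otimes W$ has scattering principal symbol $ic(\xi)$; this is the only property of it that we use. Let $\Phi:W_L\to W_R$ be smooth, with $\Phi/m$ unitary over $\partial M$ for some $m>0$. Let $\boldsymbol\Phi=\Phi+\Phi^*$, acting on $W$. The chiral Dirac operator with Higgs field $\Phi$ is
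\[
\D_\Phi=\D+\boldsymbol\Phi:\ (S^+\otimes W_L)\oplus(S^-\otimes W_R)\longrightarrow(S^-\otimes W_L)\oplus(S^+\otimes W_R).
\]

The operator $P=\jx\D_\Phi\in\Psi^1$ is of real principal type, with
\[
p_0=\frac{ic(\xi)+\boldsymbol\Phi}{\jxi},\qquad\tilde p=\frac{-ic(\xi)+\boldsymbol\Phi}{\jxi},\qquad f_0=\frac{g^{-1}(\xi,\xi)+m^2}{\jxi^2}.
\]
Indeed, $\boldsymbol\Phi$ commutes with $c(\xi)$, and $\boldsymbol\Phi^2=m^2$ over $\partial M$. Since $m>0$, the zero set of $f_0$ in $\bS$ avoids the zero section. So the required differentials of $f_0$ are already non-zero in the fiber directions.

We call $\D_\Phi$ non-trapping if $P$ is. A \emph{Feynman realization} of $\D_\Phi$ is the operator
\[
\D_\Phi:\{u\in H^{s,\ell}:\D_\Phi u\in H^{s,\ell+1}\}\longrightarrow H^{s,\ell+1}
\]
for admissible orders with $N_-=0$. For a Lorentzian metric of signature $(-,+,\dots,+)$, this means propagation along $H_f$ on both sheets of the mass shell, which is the usual Feynman condition.

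\subsection{The index}
The triple $(W_L,W_R,\Phi)$ defines a class in $K(M,\partial M)$. We denote its Chern character by $\ch(W_L,W_R,\Phi)$.

\begin{theorem}\label{thm:dirac}
If $\D_\Phi$ is non-trapping, then it has Feynman realizations. Every Feynman realization is Fredholm, and
\[
\ind\D_\Phi=\int_M\widehat A(M)\,\ch(W_L,W_R,\Phi).
\]
If $M=\overline{\R^n}$ and $g$ is close enough, as a scattering metric, to a constant metric of any signature, then $\D_\Phi$ is non-trapping.
\end{theorem}

\begin{proof}
Existence follows from Proposition \ref{prop:nt}. By Theorem \ref{thm:index}, the index is $\tind[p_0-i\tilde p^{\,*}]$, and by \eqref{eq:wick},
\[
p_0-i\tilde p^{\,*}=(1-i)\,\frac{i\hat c(\xi)+\boldsymbol\Phi}{\jxi}.
\]
Up to the scalar factor and a change of sign on $S^-\otimes W_R$, this symbol is
\[
\begin{pmatrix}i\hat c(\xi)&-\Phi^*\\ \Phi&-i\hat c(\xi)\end{pmatrix}.
\]
It represents the product in $K$-theory of the Riemannian Dirac symbol with $(W_L,W_R,\Phi)$. Its topological index is the stated integral \cite{AS}.

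For a constant metric $g_0$, let $a=\sum_jx_j\,(g_0^{-1}\xi)_j$ and $\omega=ha$. On $\Sigma$ we have
\[
H_f\omega+\beta_0\omega=hH_fa=\frac{2\,|g_0^{-1}\xi|^2}{\jxi^2}>0,
\]
where $|\cdot|$ is the Euclidean norm. By compactness, this inequality persists under $C^1$-small changes of the scattering metric. So \eqref{eq:escape} holds.
\end{proof}

\begin{example}
Let $(M,g)$ be a small perturbation of four-dimensional Minkowski space, and let $W_L=W_R=M\times\C^2$. Suppose that $\Phi/m$ restricts on $\partial M=S^3$ to a map into $SU(2)$ of degree $k$. Then $\ind\D_\Phi=\pm k$, with the sign fixed by the orientation of $SU(2)$. For $k\neq0$, no Feynman realization of $\D_\Phi$ is invertible, whatever the gauge connection and the values of $\Phi$ in the interior.
\end{example}

\end{document}
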